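\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bH}{\mathbf H}\newcommand{\bA}{\mathbf A}\newcommand{\bG}{\mathbf G}
\newcommand{\bD}{\mathbf D}\newcommand{\bC}{\mathbf C}
\newcommand{\sD}{\mathsf D}\newcommand{\sC}{\mathsf C}
\newcommand{\E}{\mathbb E}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}\newcommand{\eps}{\varepsilon}
\newcommand{\reg}{\operatorname{reg}}\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Strong Asymptotic Freeness of Randomly Relabelled\\ Permutation Representations}
\author{Claude}
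\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the extreme eigenvalues that arise when two deterministic bounded-degree structures on $n$ points are superimposed after one of them is relabelled uniformly at random. We prove that if two permutation representations converge strongly, then so does their randomly relabelled free product, provided that each nontrivial group element has $o(\sqrt n)$ fixed points. The order $\sqrt n$ is optimal. This is the analogue for permutations of the Collins--Male theorem on Haar unitary and deterministic matrices. Without any strong convergence hypothesis, we find the limit of the second eigenvalue of the union of two Schreier graphs, and the alignment of its outlier eigenspaces with those of the layers. As an application, we obtain the exact condition under which a graph of large girth becomes nearly Ramanujan when random matchings are added. The proof uses a Schur complement with respect to a small random set of vertices, and requires no traces of high powers.
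\end{abstract}

\section{Introduction}

Take two regular graphs on the same $n$ vertices, relabel the second by a uniformly random permutation $P$, and superimpose them. The union has adjacency matrix $A_1+P^{-1}A_2P$. If $P$ were a Haar unitary matrix, free probability would describe its whole spectrum, including the edges and the outliers. For a permutation, the bulk of the spectrum is well understood, but sharp results at the edge have required the layers themselves to be random or very simple. Friedman's theorem \cite{Fr}, for instance, covers layers that are perfect matchings. The problem addressed here is whether one random relabelling creates freeness at the level of operator norms when the layers are deterministic, such as two explicit expanders.

We formulate the problem for group actions. Let $\Gamma_1,\Gamma_2$ be groups with finite symmetric generating sets $\cS_1,\cS_2$ not containing the identity $e$. For $n$ in an infinite set of integers, each $\Gamma_i$ acts on $V=\{1,\dots,n\}$ from the right. Let $\pi_i$ be the associated representation on $\C^V$, and let $\ell^2_0$ be the invariant subspace of vectors with sum zero. The right regular representation of a group is denoted by $\reg$.

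Let $P$ be a uniform permutation of $V$, and write $v\circ t$ for the given action of $\Gamma_2$. The free product $\Gamma=\Gamma_1*\Gamma_2$ acts on $V$ as follows: $\Gamma_1$ acts as given, and
\[
vt=P^{-1}\bigl((Pv)\circ t\bigr),\qquad t\in\Gamma_2 .
\]
We set $(\pi(\gamma)x)_v=x_{v\gamma}$, and let $\Fix(\gamma)$ be the number of fixed points of $\gamma$.

\begin{assumption}[On the fixed points]\label{as1}
For $i=1,2$ and every $h\in\Gamma_i\setminus\{e\}$, we have $\Fix(h)=o(\sqrt n)$.
\end{assumption}

\begin{assumption}[On the layers]\label{as2}
For $i=1,2$, the representation $\pi_i$ converges strongly, that is, $\|\pi_i(a)|_{\ell^2_0}\|\to\|\reg(a)\|$ for every $a\in\C[\Gamma_i]$.
\end{assumption}

\begin{remark}\label{sharp}
Assumption \ref{as2} is necessary for strong convergence of $\pi$. The order $\sqrt n$ in Assumption \ref{as1} cannot be raised. Indeed, let $\Gamma_1=\Gamma_2=\Z$, with each generator fixing $\lfloor c\sqrt n\rfloor$ points and permuting the others in one cycle. Assumption \ref{as2} holds. With probability tending to $1-\exp(-c^2)$, some point is fixed by all of $\Gamma$. The sum of the two generators and their inverses then has norm $4$ on $\ell^2_0$, whereas its norm in the regular representation is $2\sqrt3$.
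\end{remark}

\subsection{Previous related theoretical results}

Strong asymptotic freeness was discovered by Haagerup and Thorbj\o rnsen \cite{HT} for Gaussian matrices. The model for our work is the following extension.

\begin{theorem}[Collins and Male \cite{CM}]
Let $X_n$ and $Y_n$ be tuples of deterministic $n\times n$ matrices, each converging strongly, and let $U_n$ be Haar unitary. Then $(X_n,U_n^*Y_nU_n)$ converges strongly to a free pair of copies of the two limits.
\end{theorem}

Belinschi, Bercovici, Capitaine and F\'evrier \cite{BBCF} described the outliers of $X_n+U_n^*Y_nU_n$ and their eigenvectors by subordination functions.

For permutations, freeness in the sense of traces goes back to Nica \cite{Ni}. It was extended to arbitrary permutation invariant families, with amalgamation over the diagonal, in \cite{ACDGM}. Such results do not exclude $o(n)$ outliers. Bordenave and Collins \cite{BC}, building on \cite{Fr,Bo}, proved strong convergence for independent uniform permutations and matchings, and a second proof was given in \cite{CGTV}. Strongly convergent permutation representations are also known for limit groups \cite{LM} and for random actions of surface groups \cite{MPV}. For random regular graphs, the fluctuations at the edge were found in \cite{HMY}. None of these results allows an arbitrary deterministic layer.

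Two earlier results do allow one. Marcus, Spielman and Srivastava \cite{MSS} show that \emph{some} permutation makes the second eigenvalue of $A_1+P^{-1}A_2P$ at most the largest root of a finite free convolution. Their bound is one-sided and does not describe a typical permutation. Bordenave, Qiu and Zhang \cite{BQZ} bound the second eigenvalue in modulus of the product of a random permutation and a sparse bistochastic matrix, which concerns one particular non-Hermitian polynomial. To our knowledge, the analogues of \cite{CM} and \cite{BBCF} for randomly relabelled permutation representations have remained open.

\subsection{Contributions and Overview of Results}

The first result is that Assumptions \ref{as1} and \ref{as2} imply strong convergence of $\pi$. No structure beyond these assumptions is required of the groups or the actions.

The second result drops Assumption \ref{as2} and treats sums of two layers. A large eigenvalue of one layer is absorbed by the bulk if it lies below an explicit threshold, and otherwise produces an outlier. The location of the outlier and its alignment with the original eigenvector are the same as in the unitarily invariant model.

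The method comes from the work of Pu, Zhang and Hu \cite{PZH} on spiked canonical correlation analysis. They split an eigenvector into a few coordinates and the rest, and eliminate the rest by a Schur complement. They then combine the randomness of the coupling between the two blocks with the normalization of the eigenvector. In their setting the spectrum of the large block is known in advance. Here the large block may have the very outliers that we want to exclude. We overcome this by taking the small block to be a random set of $\delta n$ vertices. The unknown outliers span only $o(n)$ dimensions, and the $\delta n$ values of $P$ on the small block supply enough randomness to control all of them at once.

Several other ingredients are borrowed. Resampling after the removal of vertices is the cavity method, used for random regular graphs in \cite{BHY}. The separate treatment of large and small entries of a vector is in the spirit of Kahn and Szemer\'edi \cite{FKS}. The resolvent identities on free products are classical \cite{Wo,Le,BC}. Green functions of a limiting graph are used to describe outlier eigenvectors of sparse random graphs in \cite{DM}.

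\subsection{Organization and notation}

Section \ref{s2} states the theorems, and Section \ref{s3} applies them to graphs of large girth. Section \ref{s4} derives the theorems from three lemmas, which are proved in Sections \ref{s5} and \ref{s6}. Section \ref{s7} proves the application.

We write $|\gamma|$ for word length in $\cS=\cS_1\cup\cS_2$. The \emph{letters} of $\gamma\in\Gamma$ are the factors of its reduced decomposition, taken alternately from $\Gamma_1\setminus\{e\}$ and $\Gamma_2\setminus\{e\}$. The set of elements whose first letter lies in $\Gamma_i$ is $W_i$. Bold symbols denote operators on the infinite groups. ``With high probability'' means with probability tending to one. Constants $C$ do not depend on $n$ or on the small parameters of a proof.

\section{Main Results}\label{s2}

\begin{theorem}[Strong convergence]\label{th1}
Under Assumptions \ref{as1} and \ref{as2}, for every $a\in\C[\Gamma]$,
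\[
\|\pi(a)|_{\ell^2_0}\|\xrightarrow{p}\|\reg(a)\| ,
\]
and $\Fix(\gamma)=o_p(\sqrt n)$ for every $\gamma\ne e$. The same holds for any fixed number of factors with independent relabellings.
\end{theorem}

\begin{remark}
The theorem applies conditionally to independent random layers that satisfy the assumptions in probability. With factors $\Z$ or $\Z/2\Z$, it contains the strong convergence of uniform permutations and matchings \cite{BC}, which our proof does not use. It also shows that if $\Gamma_1$ has actions satisfying the two assumptions, then so do $\Gamma_1*\Gamma_1$ and $\Gamma_1*\Z$.
\end{remark}

The second theorem needs some notation. Fix $r\ge1$ and $r\times r$ matrices $a_s$, $s\in\cS\cup\{e\}$, with $a_{s^{-1}}=a_s^*$. On $\C^r$-valued vectors, define
\begin{equation}\label{pencil}
A_i=\sum_{s\in\cS_i}a_s\otimes\pi(s),\qquad H=a_e+A_1+A_2 .
\end{equation}
Let $\bA_i$ on $\ell^2(\Gamma_i;\C^r)$ and $\bH$ on $\ell^2(\Gamma;\C^r)$ be the same expressions in the regular representations. Let $\lambda_*$ be the top of the spectrum of $\bH$. For $z>\lambda_*$, put
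\begin{equation}\label{omega}
\Sigma_i(z)=\bH_{e,W_i}(z-\bH_{W_i,W_i})^{-1}\bH_{W_i,e},\qquad
\omega_i(z)=z-a_e-\Sigma_{3-i}(z).
\end{equation}
The $\omega_i$ are the subordination functions of free probability. They are continuous and strictly increasing in $z$.

\begin{theorem}[Second eigenvalue and alignment]\label{th2}
Let Assumption \ref{as1} hold, and let $r=1$, $a_e=0$ and $a_s\in\mathbb R$.
\begin{enumerate}
\item[(i)] If $\lambda_{\max}(A_i|_{\ell^2_0})\to\theta_i$ for $i=1,2$, then
\[
\lambda_{\max}(H|_{\ell^2_0})\xrightarrow{p}\rho:=\inf\{z>\lambda_*:\ \omega_1(z)>\theta_1,\ \omega_2(z)>\theta_2\}.
\]
\item[(ii)] Let $u\in\ell^2_0$ be a deterministic unit eigenvector of $A_1$ whose eigenvalue tends to $\theta$, and let $\theta_c=\omega_1(\lambda_*+)$. The spectral measure of $H$ at $u$ converges weakly in probability to the measure with Cauchy transform $1/(\omega_1(z)-\theta)$. If $\theta<\theta_c$, this measure has no mass on $[\lambda_*,\infty)$. If $\theta>\theta_c$, its restriction to $(\lambda_*,\infty)$ is one atom, located at $\rho_\theta=\omega_1^{-1}(\theta)$, of mass $1/\omega_1'(\rho_\theta)$.
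\end{enumerate}
\end{theorem}

\begin{remark}
Changing the signs of the $a_s$ gives the smallest eigenvalue. No delocalization of $u$ is assumed. Part (ii) describes alignment with a spectral subspace, and we do not claim that the outlier is a simple eigenvalue. The method gives no rate of convergence.
\end{remark}

\section{Adding Random Matchings to a Graph of Large Girth}\label{s3}

When $\Gamma$ has a tree as its Cayley graph, Theorem \ref{th2} becomes explicit.

\begin{proposition}\label{pro}
Fix $d\ge2$ and $k\ge1$, and put $D=d+k$. Let $G_n$ be $d$-regular graphs on an even number $n$ of vertices, with girth tending to infinity and second eigenvalue tending to $\theta$. Assume that $d$ is even or that $G_n$ has a proper $d$-edge-colouring. Let $G_n'$ be the multigraph obtained by adding $k$ independent uniform perfect matchings. Then
\[
\lambda_2(G_n')\xrightarrow{p}
\begin{cases}
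2\sqrt{D-1}, & \theta\le\theta_c:=\dfrac{2d+k-2}{\sqrt{D-1}},\\[3mm]
\theta+\dfrac{2k}{\theta+\sqrt{\theta^2-4(d-1)}}, & \theta>\theta_c .
\end{cases}
\]
The same formula relates the limits of $-\lambda_{\min}(G_n)$ and $-\lambda_{\min}(G_n')$.
\end{proposition}

The proof is given in Section \ref{s7}.

\begin{remark}
For $k=1$ the threshold is $(2d-1)/\sqrt d$, which exceeds $2\sqrt{d-1}$. One random matching therefore turns any Ramanujan graph as in the proposition into a nearly Ramanujan graph of degree $d+1$. If $k\ge(d-1)(d-2)$, then $\theta_c\ge d$. In that case $G_n'$ is nearly Ramanujan for every such $G_n$, even a disconnected one.
\end{remark}

\section{Proof of Main Theorems}\label{s4}

From now on Assumption \ref{as1} holds and $H$ is as in \eqref{pencil}, with arbitrary $r$. We write $\ell^2_0$ also for $\ell^2_0\otimes\C^r$. The number $M=\sum_s\|a_s\|$ bounds the norms of $H$ and $\bH$.

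\subsection{Schur Complement Reduction}

For $z>\lambda_*$, let $\bG=(z-\bH)^{-1}$. By left invariance, its $r\times r$ blocks have the form $\bG(h,h')=\bG(h^{-1}h')$. Since $\bG$ is bounded,
\begin{equation}\label{l2}
\sum_{\gamma\in\Gamma}\|\bG(\gamma)\|^2<\infty .
\end{equation}
Put $g=\bG(e)$. Let $\bD$ be the restriction of $\bH$ to $\Gamma\setminus\{e\}$, and let $\bC=\bH_{\Gamma\setminus\{e\},e}$. The operator $\bD$ has no entries between $W_1$ and $W_2$. Block inversion with respect to $\{e\}$ therefore gives
\begin{equation}\label{block}
g^{-1}=z-a_e-\Sigma_1-\Sigma_2,\qquad
\bG(w,e)g^{-1}=\bigl((z-\bD)^{-1}\bC\bigr)(w)\quad(w\ne e),
\end{equation}
and $\bG(w,w')=\bG(w,e)g^{-1}\bG(e,w')$ for $w\in W_1$, $w'\in W_2$, and likewise with $W_1,W_2$ exchanged. Consequently,
\begin{equation}\label{markov}
\sum_{s\in\cS_i}a_s\bG(s,e)g^{-1}=\Sigma_i,\qquad
g^{-1}\bG(h_1\cdots h_m)=\prod_{j=1}^m g^{-1}\bG(h_j),
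\end{equation}
where $h_1,\dots,h_m$ are the letters of a reduced word.

The complement of $\Gamma_1$ in $\Gamma$ is the disjoint union of the sets $hW_2$, $h\in\Gamma_1$, and $hW_2$ is attached only to $h$. The Schur complement of $z-\bH$ onto $\Gamma_1$ is thus $\omega_1-\bA_1$. The same holds for $\Gamma_2$, so
\begin{equation}\label{sub}
\bG_{\Gamma_i,\Gamma_i}=(\omega_i-\bA_i)^{-1},\qquad \omega_i-\bA_i\succeq z-\lambda_* .
\end{equation}
On the finite set $V$, the first identity in \eqref{block} yields
\begin{equation}\label{split}
z-H=(\omega_1-A_1)+(\omega_2-A_2)-g^{-1}.
\end{equation}

We call $z>\lambda_*$ \emph{admissible} if there is $c>0$ such that
\begin{equation}\label{adm}
\omega_i(z)-A_i\succeq c\quad\text{on }\ell^2_0,\qquad i=1,2,
\end{equation}
for all large $n$. This condition does not depend on $P$, and it persists when $z$ increases. Both theorems rest on the following bound, which holds for admissible $z$:
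\begin{equation}\label{key}
\lambda_{\max}(H|_{\ell^2_0})\le z+o_p(1).
\end{equation}

\subsection{Technical Lemmas}

We use two known results.

\begin{lemma}[Linearization, Pisier \cite{Pi}]\label{pisier}
Let $\mathcal A,\mathcal B$ be unital $C^*$-algebras, with $\mathcal A$ generated by unitaries $u_j$. A unital completely contractive map from the span of $1$ and the $u_j$ to $\mathcal B$ that sends each $u_j$ to a unitary extends to a $*$-homomorphism on $\mathcal A$.
\end{lemma}

\begin{lemma}[Concentration for permutations, Maurey \cite{Ma}]\label{maurey}
Let $F$ be a real function of a uniform bijection between two sets of size $m$. If exchanging two values changes $F$ by at most $b$, then $\mathbb P(|F-\E F|>y)\le2\exp(-y^2/(8mb^2))$.
\end{lemma}

The next three lemmas are proved in Section \ref{s5}.

\begin{lemma}[Single words]\label{words}
\textup{(a)} For $\gamma\ne e$, we have $\E\Fix(\gamma)=o(\sqrt n)$.
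\textup{(b)} For $\gamma\notin\Gamma_1$ and deterministic scalar unit vectors $u\in\ell^2_0$, we have $\ip u{\pi(\gamma)u}\xrightarrow{p}0$.
\end{lemma}

By (a) and the method of moments, the empirical spectral distribution of any self-adjoint matrix polynomial in $\pi$ converges in probability to its counterpart in the regular representation. The support of the limit is the whole spectrum of that counterpart, because the canonical trace is faithful. In particular, $H$ has $o_p(n)$ eigenvalues above any fixed $\lambda_0>\lambda_*$, and
\begin{equation}\label{lower}
\lambda_{\max}(H|_{\ell^2_0})\ge\lambda_*-o_p(1),\qquad
\|\pi(a)|_{\ell^2_0}\|\ge\|\reg(a)\|-o_p(1).
\end{equation}

\begin{lemma}[Vectors with small support]\label{small}
Let $z$ be admissible. For every $\eps>0$ there is $\delta>0$ such that, with high probability, every $x$ supported on a set $U$ with $|U|\le\delta n$ satisfies
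\[
\ip x{(z-H)x}\ge-\eps\,|U|\max_v|x_v|^2 .
\]
\end{lemma}

\begin{lemma}[Bounded vectors]\label{bounded}
Let $z$ be admissible and $K,\eps>0$. With high probability, every $x\in\ell^2_0$ with $\max_v|x_v|\le K$ satisfies $\ip x{(z-H)x}\ge-\eps n$.
\end{lemma}

\subsection{Proofs of Main Results}

We first obtain \eqref{key} by cutting a vector into one bounded piece and several pieces of small support. The two theorems then follow from \eqref{key}.

\begin{proof}[Proof of \eqref{key}]
Fix $L\ge1$. Take $\delta\le L^{-2}$ from Lemma \ref{small} with $\eps=\exp(-2L)/L$. Work on the event of that lemma and of Lemma \ref{bounded} with $K=\delta^{-1/2}\exp(L)+1$ and $\eps=1/L$. Let $x\in\ell^2_0$ with $\|x\|^2=n$.

\medskip\noindent\textbf{Step 1: Cutting by size.}
For $\sigma\in[0,L]$ and $j\ge1$, put $T_j=\delta^{-1/2}\exp(\sigma+(j-1)L)$. Let $x^0$ keep the entries of $x$ with $|x_v|<T_1$, and let $x^j$ keep those with $T_j\le|x_v|<T_{j+1}$. For uniform $\sigma$, two entries of sizes $a,b>0$ fall in different pieces with probability at most $|\log(a/b)|/L$. Since $ab|\log(a/b)|\le(a^2+b^2)/2$, some $\sigma$ satisfies
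\[
\Bigl|\ip x{Hx}-\sum_{j\ge0}\ip{x^j}{Hx^j}\Bigr|\le Mn/L .
\]

\noindent\textbf{Step 2: The large entries.}
At most $\delta n$ entries have size at least $T_1$. For $j\ge1$, the nonzero entries of $x^j$ have sizes within a factor $\exp(L)$ of each other. Lemma \ref{small} gives $\ip{x^j}{(z-H)x^j}\ge-\|x^j\|^2/L$.

\medskip\noindent\textbf{Step 3: The bounded piece.}
By the Cauchy--Schwarz inequality, the mean of $x-x^0$ has size at most $\sqrt\delta\le1/L$. The same is then true of the mean of $x^0$. Subtracting this mean and applying Lemma \ref{bounded} gives $\ip{x^0}{(z-H)x^0}\ge-Cn/L$.

Altogether $\ip x{(z-H)x}\ge-Cn/L$, and $L$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
Let $\mathcal B$ be the $C^*$-algebra of bounded sequences of operators on the spaces $\ell^2_0$, modulo sequences tending to zero. By Assumption \ref{as2}, $\pi_i$ defines a $*$-homomorphism $C^*_r(\Gamma_i)\to\mathcal B$. Such a map preserves positivity of matrices over the algebra. By \eqref{sub}, every $z>\lambda_*$ is therefore admissible, and \eqref{key} gives $\lambda_{\max}(H|_{\ell^2_0})\le\lambda_*+o_p(1)$ for every $H$ of the form \eqref{pencil}.

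Apply this to the Hermitian dilation of $X=\sum_{s\in\cS\cup\{e\}}b_s\otimes\pi(s)$, where the $b_s$ are arbitrary square matrices. We get
\[
\|X|_{\ell^2_0}\|\le\Bigl\|\sum_sb_s\otimes\reg(s)\Bigr\|+o_p(1).
\]
Every subsequence has a further subsequence along which, almost surely, this bound holds with an $o(1)$ error for all $b_s$ with rational entries, and hence for all $b_s$. Along it, the map $\reg(s)\mapsto(\pi(s)|_{\ell^2_0})_n\in\mathcal B$ is completely contractive. Lemma \ref{pisier} extends it to a $*$-homomorphism of $C^*_r(\Gamma)$. Thus $\limsup\|\pi(a)|_{\ell^2_0}\|\le\|\reg(a)\|$ for all $a\in\C[\Gamma]$. Together with \eqref{lower}, this proves convergence in probability.

The bound on fixed points is Lemma \ref{words}(a). So $\pi$ satisfies both assumptions almost surely along a further subsequence of any subsequence. Conditioning on $\pi$ and using induction gives the statement for more factors.
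\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
\textbf{Part (ii).} Let $\theta_n$ be the eigenvalue of $u$. For $w\in\{e\}\cup W_2$, put $u_w=\pi(w^{-1})u$. Then
\[
Hu_w=\sum_{s\in\cS}a_su_{ws^{-1}}\quad(w\in W_2),\qquad
Hu_e=\theta_nu_e+\sum_{t\in\cS_2}a_tu_{t^{-1}} .
\]
Let $\bH^\theta$ be the restriction of $\bH$ to $\{e\}\cup W_2$, with $\theta$ added to its $(e,e)$ entry. The two relations give $H^mu=\sum_w(\bH^{\theta_n})^m(w,e)\,u_w$, a finite sum. By Lemma \ref{words}(b), $\ip u{u_w}\to0$ in probability for $w\in W_2$. Hence $\ip u{H^mu}\to(\bH^\theta)^m(e,e)$ for every $m$.

By block inversion, the spectral measure of $\bH^\theta$ at $e$ has Cauchy transform
\[
\frac1{z-\theta-\Sigma_2(z)}=\frac1{\omega_1(z)-\theta}.
\]
If $\theta<\theta_c$, this function is analytic and bounded on $(\lambda_*,\infty)$. If $\theta>\theta_c$, its only singularity there is a simple pole at $\rho_\theta$ with residue $1/\omega_1'(\rho_\theta)$.

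\textbf{Part (i).} Every $z>\rho$ is admissible, so \eqref{key} gives the upper bound. If $\rho=\lambda_*$, the lower bound is \eqref{lower}. Otherwise $\omega_i(\rho)=\theta_i$ for some $i$. Conjugating by $P$ exchanges the roles of the layers, so we may take $i=1$. Part (ii), applied to a top eigenvector of $A_1|_{\ell^2_0}$, gives an atom at $\rho$, and the lower bound follows.
\end{proof}

\section{Proofs of Technical Lemmas}\label{s5}

\begin{proof}[Proof of Lemma \ref{words}]
For $\gamma\in\Gamma_1$, part (a) is Assumption \ref{as1}. Otherwise write $\gamma=h\gamma'h'$, where $h,h'\in\Gamma_1$ and $\gamma'$ begins and ends with letters from $\Gamma_2$. Computing $v\gamma'$ requires a fixed number of alternating evaluations of $P$ and $P^{-1}$. Call the path from $v$ \emph{fresh} if these evaluations involve distinct pairs $(v',Pv')$. This notion is unchanged when the path is reversed.

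Reveal the evaluations one at a time. Each new value is uniform on $n-O(1)$ points. The next evaluation is new unless this value is fixed by the next letter or is sent by it to a revealed point. By Assumption \ref{as1}, uniformly in $v,v'$,
\begin{equation}\label{fresh}
\mathbb P(\text{path from $v$ not fresh})=o(n^{-1/2}),\qquad
\mathbb P(\text{fresh and }v\gamma'=v')\le2/n .
\end{equation}
Since $v\gamma=v$ means $(vh)\gamma'=vh'^{-1}$, part (a) follows. Revealing two paths in succession also shows that, uniformly in $v\ne v'$, the pair $(v\gamma',v'\gamma')$ is within $o(1)$ in total variation of two independent uniform points.

For (b), it suffices to bound $\ip{u'}{\pi(\gamma')u''}$ for deterministic unit vectors $u',u''\in\ell^2_0$. Split each of them into a bounded part, with entries of size at most $K/\sqrt n$, and a remainder. The remainder has at most $n/K^2$ nonzero entries, so its $\ell^1$ norm is at most $\sqrt n/K$.

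By \eqref{fresh} for $\gamma'$ and $\gamma'^{-1}$, the matrix $\E\pi(\gamma')$ is the sum of two nonnegative matrices. One has entries at most $2/n$, and the other has row and column sums $o(1)$. Each term involving a remainder therefore has expected absolute value at most $2/K+o(1)$.

The bounded part of $u''$ has mean of size at most $1/(K\sqrt n)$. By the statement about pairs, the term with two bounded parts has second moment at most $K^{-2}+o(1)$. Now let $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{small}]
Fix $\eps\in(0,1)$. It suffices to prove the bound with $C\eps$ in place of $\eps$.

\medskip\noindent\textbf{Step 1: One layer.}
Let $Q_i$ equal $\omega_i-A_i$ on $\ell^2_0$ and the identity on constant vectors. By \eqref{sub} and \eqref{adm}, the spectra of $Q_i$ and $\omega_i-\bA_i$ lie in a fixed compact interval of $(0,\infty)$. Choose a polynomial $p$, of degree $R$, within $\eps$ of $y\mapsto1/y$ on that interval. Let $Z_i$ be the set of points fixed by some $h\in\Gamma_i\setminus\{e\}$ with $|h|\le R$. Then $\zeta:=1+|Z_1|+|Z_2|$ is deterministic and $o(\sqrt n)$.

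For $v\notin Z_i$, the $(v,v)$ block of $p(\omega_i-A_i)$ equals the $(e,e)$ block of $p(\omega_i-\bA_i)$. It differs from the $(v,v)$ block of $p(Q_i)$ by $O(1/n)$. By \eqref{sub}, we get $\|Q_i^{-1}(v,v)-g\|\le3\eps$ for large $n$.

A positive definite $Q$ satisfies $\ip x{Qx}\ge\ip{x_v}{(Q^{-1}(v,v))^{-1}x_v}$. If $x$ has at most $\delta n$ nonzero entries, its projection on the constants has squared norm at most $\delta\|x\|^2$. For such $x$, and $\delta\le\eps$, we obtain
\begin{equation}\label{layer}
\ip x{(\omega_i-A_i)x}\ge-C\eps\|x\|^2+
\begin{cases}
0&\text{always},\\
\ip{x_v}{g^{-1}x_v}&\text{for any }v\notin Z_i .
\end{cases}
\end{equation}

\noindent\textbf{Step 2: Small sets are almost trees of clusters.}
Let $\mathcal G_i$ be the graph on $V$ with edges $\{v,vs\}$, $s\in\cS_i$. We may assume that $U$ is connected in $\mathcal G_1\cup\mathcal G_2$, since the quadratic form splits over components. The components of $\mathcal G_i[U]$ are the \emph{clusters of type $i$}. Such a cluster is \emph{exceptional} if it meets $Z_i$, and \emph{regular} otherwise.

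Let $m=|U|$, let $q$ be the number of exceptional clusters, and let $m-f$ be the number of regular ones. Form a multigraph $\mathcal J$ whose nodes are the clusters, with one edge for each $v\in U$ joining the two clusters that contain $v$. It is connected and has $m$ edges and $m-f+q$ nodes. Hence $q\le f+1$.

We claim that for small $\delta$, with high probability, every connected $U$ with $m\le\delta n$ has $f\le\eps m$. In a graph of bounded degree, at most $C^j$ connected sets of size $j$ contain a given vertex. Choose one root in each cluster, in $Z_i$ if the cluster is exceptional. The number of $m$-sets in one layer with $k'$ regular and $q'$ exceptional clusters is then at most
\[
C^m\frac{n^{k'}}{k'!}\frac{\zeta^{q'}}{q'!}\le C^m\Bigl(\frac nm\Bigr)^{k'}\Bigl(\frac\zeta m\Bigr)^{q'},
\]
where we used $m^j/j!\le\exp(m)$ and enlarged $C$. We count $U$ in the first layer and $PU$ in the second. The permutation $P$ maps one given $m$-set onto another with probability $\binom nm^{-1}\le(m/n)^m$. For $f\ge1$ and $q\le f+1$, the expected number of sets with parameters $m,f,q$ is therefore at most
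\[
C^m\Bigl(\frac mn\Bigr)^f\Bigl(\frac\zeta m\Bigr)^q\le C^m\max\Bigl(\frac mn,\frac{\zeta^2}n\Bigr)^f .
\]
The last inequality follows by considering $m\ge\zeta$ and $m<\zeta$ separately. Summing over $q$ and $f>\eps m$ gives at most $C^m\max(m/n,\zeta^2/n)^{\eps m}$. If $C\delta^\eps\le1/2$, this is at most $2^{-m}$ for large $n$ and all $m\le\delta n$. It tends to zero for each fixed $m$. Dominated convergence proves the claim.

\medskip\noindent\textbf{Step 3: Assigning vertices to clusters.}
Take a spanning tree of $\mathcal J$ and choose its root as follows. If $q\ge1$, the root is an exceptional cluster. If $q=0$ and $\mathcal J$ is not a tree, the root is an endpoint of an edge outside the spanning tree, and we assign that edge to the root. Otherwise the root is arbitrary. Assign to each regular cluster other than the root the edge leading to its parent.

Each regular cluster has now received at most one of its own vertices, and no vertex is used twice. The number of unassigned vertices is $\max(f,0)\le\eps m$.

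The form of $\omega_i-A_i$ at $x$ is the sum of its values on the clusters of type $i$. Apply \eqref{layer} to each cluster, using the assigned vertex when there is one. In \eqref{split}, the term $-\ip{x_v}{g^{-1}x_v}$ then cancels for every assigned $v$. What remains is
\[
\ip x{(z-H)x}\ge-C\eps\|x\|^2-\|g^{-1}\|\,\eps m\max_v|x_v|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{bounded}]
Suppose that, along a subsequence, a violating vector exists with probability bounded below. Let $x_n$ be such a vector when there is one, and zero otherwise.

\medskip\noindent\textbf{Step 1: A limiting eigenvector.}
Let $\lim$ denote the limit along a free ultrafilter on this subsequence. Let $\mathcal V$ be the space of sequences $f=(f_n)$, where $f_n$ is a scalar vector in $\ell^2_0$ depending on $P$, with entries bounded uniformly in $n$ and $P$. The seminorm $\|f\|^2=\lim\E\|f_n\|^2/n$ defines a Hilbert space $\mathcal H$ after quotient and completion. The group $\Gamma$ acts unitarily on $\mathcal H$, and we keep the notation $\pi$, $A_i$, $H$ for this action.

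The element $(x_n)$ shows that the top $\lambda$ of the spectrum of $H$ on $\mathcal H^r$ exceeds $z$. So there are unit vectors $x^{(j)}\in\mathcal V^r$ with $\|(\lambda-H)x^{(j)}\|\to0$. In an ultrapower $\mathcal K$ of $\mathcal H$, they define a unit vector $\xi\in\mathcal K^r$ with $H\xi=\lambda\xi$.

From here on, $\bG$, $g$, $\Sigma_i$ and $\omega_i$ are evaluated at $\lambda$. Since $\lambda$ is admissible, $\omega_i-A_i\succeq c$ on $\mathcal K^r$.

For $r$-tuples $\xi',\xi''$, let $[\xi',\xi'']$ be the $r\times r$ matrix of inner products of their components. On $\mathcal V^r$ it equals $\lim\E\,n^{-1}\sum_v\xi'_v\xi''^*_v$. For $w\in\Gamma$, define
\[
\eta_w(\xi)=\pi(w)\xi-\bG(w,e)g^{-1}\xi ,
\]
so that $\eta_e=0$. The randomness of $P$ enters through the next lemma, proved in Section \ref{s6}.

\begin{lemma}[Decoupling of the layers]\label{dec}
Let $\lambda>\lambda_*$, $s\in\Gamma_1\setminus\{e\}$, $t\in\Gamma_2\setminus\{e\}$ and $\eps'>0$. There is $\tau>0$ such that every $x\in\mathcal V^r$ with $\|x\|\le1$ and $\|(\lambda-H)x\|\le\tau$ satisfies $\|[\eta_s(x),\eta_t(x)]\|\le\eps'$.
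\end{lemma}

Writing $\eta_w=\eta_w(\xi)$, we conclude that
\begin{equation}\label{orth}
[\eta_s,\eta_t]=0\qquad(s\in\Gamma_1,\ t\in\Gamma_2).
\end{equation}

\noindent\textbf{Step 2: An orthogonal expansion.}
Put $\alpha=(\omega_1-A_1)\xi$ and $\beta=(\omega_2-A_2)\xi$. By \eqref{split}, $\alpha+\beta=g^{-1}\xi$. The eigenvalue equation and \eqref{markov} give
\[
\alpha=A_2\xi-\Sigma_2\xi=\sum_{t\in\cS_2}a_t\eta_t .
\]
For $h\in\Gamma_1\setminus\{e\}$, \eqref{sub} gives $\omega_1\bG(h,e)=\sum_{s\in\cS_1}a_s\bG(hs,e)$. Therefore
\[
\pi(h)\alpha=\omega_1\eta_h-\sum_{s\in\cS_1}a_s\eta_{hs}.
\]
By \eqref{orth}, $[\pi(h)\alpha,\alpha]=0$. By unitarity, $[\pi(h)\alpha,\pi(h')\alpha]=0$ for all distinct $h,h'\in\Gamma_1$.

The series $\sum_{h\in\Gamma_1}\bG(h)\pi(h)\alpha$ thus converges, by \eqref{l2}. By \eqref{sub}, the operator $\omega_1-A_1$ maps its sum to $\alpha$. That operator is injective, so the sum equals $\xi$. Hence
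\[
\beta=\sum_{h\in\Gamma_1\setminus\{e\}}g^{-1}\bG(h)\pi(h)\alpha,\qquad
[\beta,\beta]=\sum_{h\in\Gamma_1\setminus\{e\}}g^{-1}\bG(h)[\alpha,\alpha]\bG(h)^*g^{-1}.
\]
The same identities hold with $(\alpha,\Gamma_1)$ and $(\beta,\Gamma_2)$ exchanged.

\medskip\noindent\textbf{Step 3: Normalization.}
Iterate these identities and use the product formula in \eqref{markov}. For every $m\ge1$,
\[
[\alpha,\alpha]=\sum_w g^{-1}\bG(w)[\alpha,\alpha]\bG(w)^*g^{-1},
\]
where $w$ runs over the elements of $W_2$ with exactly $2m$ letters. By \eqref{l2}, the right side tends to zero as $m\to\infty$. So $\alpha=0$, and then $\xi=0$. This contradicts $\|\xi\|=1$.
\end{proof}

\section{Proof of Lemma \ref{dec}}\label{s6}

We suppress the index $n$. The entries of $x$ are bounded by some $K_0$, which will affect only terms that vanish as $n\to\infty$. Put $\nu=(\lambda-H)x$, and let $\eta_w(v)$ be the entry of $\eta_w(x)$ at $v$.

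Let $\lambda_0=(\lambda_*+\lambda)/2$, and define
\[
\varphi(y)=\frac1{\lambda-\min(y,\lambda_0)},\qquad \psi(y)=1-(\lambda-y)\varphi(y).
\]
Both functions are continuous, and $\psi$ vanishes on $(-\infty,\lambda_0]$. Fix $\eps>0$ and a polynomial $p$ with $|p-\varphi|\le\eps$ on $[-M,M]$. Constants $C_p$ may depend on $p$, but not on $x$, $\delta$ or $\tau$.

\medskip\noindent\textbf{Step 1: Removing a random block.}
Let $S$ contain each point of $V$ with probability $\delta$, independently of the other points and of $P$. Put $\sD=H_{S^c,S^c}$ and $\sC=H_{S^c,S}$. The rows of $(\lambda-H)x=\nu$ indexed by $S^c$ read $(\lambda-\sD)x_{S^c}=\sC x_S+\nu_{S^c}$. Applying $\varphi(\sD)$ gives
\begin{equation}\label{schur}
y:=\psi(\sD)x_{S^c}=x_{S^c}-\varphi(\sD)(\sC x_S+\nu_{S^c}).
\end{equation}
If $\sD$ had no eigenvalue above $\lambda_0$, then $y$ would vanish and \eqref{schur} would be the usual Schur complement relation. In general, $y$ lies in the spectral subspace $E$ of $\sD$ for $(\lambda_0,\infty)$. By interlacing and Lemma \ref{words}(a), $\dim E=o_p(n)$.

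Let $\tilde y=x_{S^c}-p(\sD)\sC x_S$. Its entries are bounded by a constant $K$ depending on $K_0$ and $p$. For a vector $f$, let $f^{[K]}$ be obtained by projecting each entry onto the ball of radius $K$ in $\C^r$. This map is $1$-Lipschitz and fixes $\tilde y$. Put $\hat y=y^{[K]}$, and extend all these vectors by zero on $S$. Since $\E\|x_S\|^2=\delta\,\E\|x\|^2$,
\begin{equation}\label{approx}
\lim\E\|\hat y-\tilde y\|^2/n\le\lim\E\|y-\tilde y\|^2/n\le C(\eps^2\delta+\tau^2).
\end{equation}

\noindent\textbf{Step 2: The vector $\hat y$ near $S$.}
Let $R=\max(|s|,|t|)+\deg p+1$. Call $v$ \emph{good} if $\gamma\mapsto v\gamma$ is injective on $\{|\gamma|\le R\}$. By Lemma \ref{words}(a), the expected number of points that are not good is $o(n)$. Call a good point $v\in S$ \emph{isolated} if $v\gamma\notin S$ for $0<|\gamma|\le R$.

Let $w\in\{s,t\}$ and let $v$ be isolated. The walks that contribute to $(p(\sD)\sC x_S)_{vw}$ stay within distance $R$ of $v$. They correspond exactly to walks in $\Gamma$ that start at $w$ and first reach $e$ at their last step. Thus
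\[
\tilde y_{vw}=x_{vw}-\bigl(p(\bD)\bC\bigr)(w)\,x_v .
\]
On the spectrum of $\bD$ we have $\varphi(y)=1/(\lambda-y)$. So \eqref{block} gives $|\tilde y_{vw}-\eta_w(v)|\le M\eps|x_v|$.

Given $P$, a good point belongs to $S$ without being isolated with probability at most $C_p\delta^2$. For every $v$,
\[
|\tilde y_{vw}|+|\eta_w(v)|\le C_p\sum_{|\gamma|\le R}|x_{v\gamma}| .
\]
Combining these facts with \eqref{approx}, we find that $e_w^2:=n^{-1}\sum_{v\in S}|\hat y_{vw}-\eta_w(v)|^2$ satisfies
\begin{equation}\label{Delta}
\lim\E e_w^2\le\Delta:=C(\eps^2\delta+\tau^2)+C_p\delta^2 .
\end{equation}

For $f$ vanishing on $S$, define
\[
T(f)=\frac1n\sum_{v\in S}f_{vs}f_{vt}^*,\qquad m_w(f)=\frac1n\sum_{v\in S}f_{vw}.
\]
The vectors $\eta_s(x)$ and $\eta_t(x)$ are independent of $S$ and have norm at most $C$. By \eqref{Delta} and the Cauchy--Schwarz inequality,
\begin{equation}\label{one}
\bigl\|\lim\E T(\hat y)-\delta[\eta_s(x),\eta_t(x)]\bigr\|\le C\bigl(\sqrt{\delta\Delta}+\Delta\bigr).
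\end{equation}

\noindent\textbf{Step 3: Resampling the permutation on $S$.}
Let $\mathcal F$ be generated by $S$ and $P|_{S^c}$. The matrix $\sD$, the space $E$ and the set $PS$ are $\mathcal F$-measurable. Given $\mathcal F$, the restriction $P|_S$ is a uniform bijection from $S$ onto $PS$.

Let $f$ be $\mathcal F$-measurable, zero on $S$, and bounded by $K$. For $v'\in PS$, put $f^\sharp(v')=f_{P^{-1}(v'\circ t)}$ if $v'\circ t\notin PS$, and $f^\sharp(v')=0$ otherwise. Then $f^\sharp$ is $\mathcal F$-measurable, and $f_{vt}=f^\sharp(Pv)$ for $v\in S$. The point $vs$ does not depend on $P$. Hence $m_s(f)$ and $m_t(f)$ are $\mathcal F$-measurable, and
\[
T(f)=\frac1n\sum_{v\in S}f_{vs}f^\sharp(Pv)^*,\qquad
\E[T(f)\mid\mathcal F]=\overline T(f):=\frac n{|S|}m_s(f)m_t(f)^* .
\]
Exchanging two values of $P|_S$ changes $T(f)$ by at most $4K^2/n$. By Lemma \ref{maurey}, for each fixed $b>0$,
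\[
\mathbb P\bigl(\|T(f)-\overline T(f)\|>b\mid\mathcal F\bigr)\le C\exp\bigl(-b^2n/(CK^4)\bigr).
\]

The vector $\hat y$ is not $\mathcal F$-measurable, but it belongs to the $\mathcal F$-measurable class
\[
\{f^{[K]}:\ f\in E,\ \|f\|\le CK_0\sqrt n\}.
\]
For fixed $b>0$, this class has a $b\sqrt n$-net of cardinality $\exp(O(\dim E))=\exp(o_p(n))$. Both $T$ and $\overline T$ are $2K/\sqrt n$-Lipschitz on the class. A union bound over the net, followed by $b\to0$, gives
\begin{equation}\label{ulln}
T(\hat y)-\overline T(\hat y)\xrightarrow{p}0 .
\end{equation}

\noindent\textbf{Step 4: The means.}
Since $x\in\ell^2_0$, we have $\sum_{v\in V}\eta_w(v)=0$. Given $P$, the average $n^{-1}\sum_{v\in S}\eta_w(v)$ therefore has mean zero and variance $O(1/n)$. It follows that
\[
|m_w(\hat y)|\le\sqrt{|S|/n}\;e_w+o_p(1),\qquad\text{so}\qquad
\|\overline T(\hat y)\|\le e_se_t+o_p(1).
\]
All these variables are bounded. By \eqref{Delta} and \eqref{ulln}, $\|\lim\E T(\hat y)\|\le\Delta$. Comparing with \eqref{one} gives
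\[
\|[\eta_s(x),\eta_t(x)]\|\le C\Bigl(\sqrt{\Delta/\delta}+\Delta/\delta\Bigr),\qquad
\Delta/\delta=C\eps^2+C\tau^2/\delta+C_p\delta .
\]
Choose $\eps$ small, then $\delta$, then $\tau$. None of these choices depends on $x$. \qed

\section{Proof of Proposition \ref{pro}}\label{s7}

If $d$ is even, Petersen's $2$-factor theorem represents $G_n$ as a Schreier graph of the free group $\Gamma_1$ of rank $d/2$. A proper $d$-edge-colouring represents it as a Schreier graph of $\Gamma_1=(\Z/2\Z)^{*d}$. In both cases a reduced word traces a non-backtracking walk, so a nontrivial word shorter than the girth has no fixed point. Thus Assumption \ref{as1} holds for $\Gamma_1$.

The matchings define an action of $\Gamma_2=(\Z/2\Z)^{*k}$ whose law is invariant under relabelling. By Theorem \ref{th1}, it satisfies both assumptions in probability. Passing to subsequences, we may condition on it and apply Theorem \ref{th2} with all $a_s=1$. Here $\theta_2$ is the top of the spectrum of $\bA_2$. By \eqref{sub}, the condition $\omega_2(z)>\theta_2$ holds for every $z>\lambda_*$.

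The Cayley graph of $\Gamma$ is the $D$-regular tree, so $\lambda_*=2\sqrt{D-1}$. Write $z>\lambda_*$ as $z=b^{-1}+(D-1)b$ with $0<b<(D-1)^{-1/2}$. Each edge at the root contributes $b$ to \eqref{omega}. Therefore
\[
\Sigma_2(z)=kb,\qquad \omega_1(z)=b^{-1}+(d-1)b .
\]
Letting $b\uparrow(D-1)^{-1/2}$ gives $\theta_c=(2d+k-2)/\sqrt{D-1}$. For $\theta>\theta_c$, the equation $\omega_1(z)=\theta$ has the solution $b=2/(\theta+\sqrt{\theta^2-4(d-1)})$, and then $z=\theta+kb$.

Taking all $a_s=-1$ leaves $\lambda_*$ and the $\omega_i$ unchanged, because the tree is bipartite. This gives the statement about the smallest eigenvalue. \qed

\end{document}
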